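# Which actions are Poisson boundaries? Generic random walks, topological boundaries and C\*-simplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alpeev proved that a countable group is C\*-simple if and only if it acts essentially freely on the Poisson boundary of a generic random walk. We identify this Poisson boundary, for every locally compact second countable group. A minimal strongly proximal action on a compact metrizable space is the Poisson boundary of a generic walk if and only if some point has an amenable stabilizer. Every group has such an action, and the generic stabilizers are those of the Furstenberg boundary. We also characterize the Polish $G$-spaces that are the Poisson boundary of some walk, and the countable groups that act essentially freely on all their Poisson boundaries. The latter class is strictly smaller than the class of C\*-simple groups.

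## 1. Introduction

### Terminology

Throughout, $G$ is a locally compact second countable group, for example a countable group. Let $\mathcal M$ be the set of probability measures on $G$ that are absolutely continuous with respect to Haar measure, and let $\mathcal M_s$ be the subset of symmetric ones. Both are complete in the total variation norm. A measure $\mu\in\mathcal M$ is *admissible* if its support generates a dense subsemigroup. For countable $G$, the set $\mathcal M$ contains all probability measures, and admissible means non-degenerate.

A subset $E$ of a metric space is *porous* if, for some $c>0$, every ball of radius $r<1$ contains a ball of radius $cr$ disjoint from $E$. A property holds for *typical* $\mu$ if it holds outside a countable union of porous sets. This implies that it holds for Baire generic $\mu$.

A *$G$-boundary* is a compact Hausdorff $G$-space that is minimal and strongly proximal. Equivalently, the orbit closure of every probability measure on it contains all Dirac masses. Every $G$-boundary is a factor of the Furstenberg boundary $\partial_FG$. Let $\operatorname{Sub}(G)$ be the compact metrizable space of closed subgroups of $G$, with the conjugation action. The *Furstenberg uniformly recurrent subgroup* is
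$$\mathcal A_G=\{G_z: z\in\partial_FG\}\subset \operatorname{Sub}(G).$$
It is a minimal closed invariant set. A countable group is C\*-simple if and only if $\mathcal A_G=\{\{e\}\}$ [KK, BKKO].

### Previous results

**Generic measures.** Let $G$ be countable. Alpeev [A], building on Hartman–Kalantar [HK], proved that for generic (symmetric) $\mu$ the action on the Poisson boundary is essentially free if $G$ is C\*-simple, and is not essentially free otherwise. This determines neither the boundary nor, in the second case, the stabilizers.

**Identification of the boundary.** For suitable $\mu$, the Poisson boundary is a $G$-boundary when $G$ is amenable (Kaimanovich–Vershik [KV], Rosenblatt [R]), when $G$ is a connected semisimple Lie group with finite centre (Furstenberg [F1]), and for various geometric classes of groups (Kaimanovich [Ka]). For hyperbolic groups it is the Gromov boundary whenever $\mu$ has finite entropy (Chawla–Forghani–Frisch–Tiozzo [CFFT]). However, measures of finite entropy form a meagre set. Chawla and Frisch [CF] showed that the identification can fail in infinite entropy, even for free groups, answering a question of Kaimanovich and Vershik. On ICC groups, Erschler and Kaimanovich [EK], following [FHTV], constructed special walks whose Poisson boundary is a free action described by a forest.

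**Freeness for all measures.** Cascioli, Gilabert Vio and Silva [CGS] proved that a countable group with no non-trivial finite normal subgroup and no amenable normalish subgroup acts essentially freely on all its Poisson boundaries. They also gave a sufficient condition for some *quotient* of a Poisson boundary to consist of non-trivial amenable subgroups.

### New results

**Theorem A.** *For a compact metrizable $G$-boundary $X$, the following are equivalent.*

- (a) *Some point of $X$ has an amenable stabilizer.*
- (b) *For some admissible $\mu$ and some $\mu$-stationary $\nu$, the space $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.*
- (c) *For typical $\mu\in\mathcal M$, there is a unique $\mu$-stationary probability measure $\nu$ on $X$, and $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.*
- (d) *The same holds for typical $\mu\in\mathcal M_s$.*

**Theorem B.** *Every $G$ has a compact metrizable $G$-boundary $X$ that satisfies (a)–(d) and for which $x\mapsto G_x$ is a continuous map onto $\mathcal A_G$.*

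*Consequently, for typical $\mu$ in $\mathcal M$ or in $\mathcal M_s$, there is a unique $\mu$-stationary probability measure on $\mathcal A_G$, and it is the law of the stabilizer of a random point of the Poisson boundary.*

Since $\mathcal A_G$ is minimal, it either equals $\{\{e\}\}$ or does not contain $\{e\}$. For countable $G$, Theorem B therefore contains both halves of Alpeev's theorem.

Here are two instances of Theorem A.

- The Gromov boundary of a non-elementary hyperbolic group is the Poisson boundary of a typical walk. So the Kaimanovich–Vershik question has a positive answer outside a countable union of porous sets.
- The Poisson boundary of a typical walk on $\mathrm{SL}_d(\mathbb Z)$ is already the projective space $\mathbb P^{d-1}(\mathbb R)$. Indeed, this is a boundary of $\mathrm{SL}_d(\mathbb Z)$, and a Baire generic point has central stabilizer.

Next we drop genericity, compactness and minimality. Call a point $x$ of a Polish $G$-space *focal* if there is a sequence $b_n\in G$ such that
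$$b_ngx\to x\quad\text{for Haar-almost every } g\in G .$$
Call it *bifocal* if the sequence can be chosen so that also $b_n^{-1}gx\to x$ for almost every $g$.

**Theorem C.** *Let $X$ be a Polish space with a continuous $G$-action.*

1. *If $\mu$ is admissible and $(X,\nu)$ is a $\mu$-boundary, then $\nu$-almost every point is focal and has dense orbit in $\operatorname{supp}\nu$. If $\mu$ is symmetric, almost every point is bifocal.*
2. *If $x$ is focal and $G_x$ is amenable, there are a fully supported $\mu\in\mathcal M$ and a $\mu$-stationary $\nu$ with support $\overline{Gx}$ such that $(X,\nu)$ is the Poisson boundary of $(G,\mu)$. If $x$ is bifocal, $\mu$ can be chosen symmetric. If $G$ is countable and $G_x=\{e\}$, then $\mu$ can in addition be chosen of finite entropy.*

*Thus $X$ is the Poisson boundary of some admissible (symmetric) measure, with fully supported harmonic measure, if and only if $X$ has a focal (bifocal) point with dense orbit and amenable stabilizer.*

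For countable $G$, a subgroup $H$ is focal in $\operatorname{Sub}(G)$ exactly when, for all finite $Q,Z\subset G$, there is $b\in G$ with
$$Q\cap (bz)H(bz)^{-1}=Q\cap H\qquad\text{for all } z\in Z .$$
It is bifocal when $b$ and $b^{-1}$ can both be required to satisfy this. The bifocal condition on subgroups is the hypothesis of [CGS, Theorem A].

**Theorem D.** *A countable group acts essentially freely on the Poisson boundary of every non-degenerate (symmetric) measure if and only if it has no non-trivial amenable focal (bifocal) subgroup.*

*The finitely generated C\*-simple group $F_2\wr\mathbb Z$ has a fully supported symmetric measure whose Poisson boundary is totally non-free: the stabilizers are non-trivial and the stabilizer map is injective.*

In particular, "generic" cannot be replaced by "every" in Alpeev's theorem.

**Corollary E.** *Every topologically free metrizable boundary of a countable group is the Poisson boundary of a fully supported symmetric measure of finite entropy.*

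### Sources of the method

Inserting a rare, almost invariant increment into a walk goes back to [KV, R], and variants appear in [HK, A]. Lemma 3.1 plays the role of Alpeev's decomposition lemma. Lemma 4.1 is a version of the convexity argument of Day, Glicksberg and Reiter; compare [CM]. Lemma 4.3 is the Hahn–Banach argument behind Powers averaging in [H, Ke]. The weights in Section 6 come from the record constructions of [FHTV, EK, CGS].

The new ingredient is Proposition 3.3. It proves that a boundary is maximal without using entropy, by comparing both the walk and the stationary measure with a measure on a single orbit.

## 2. Notation and quoted facts

Functions and signed measures are real. The norm $\|\cdot\|$ is total variation, normalized so that probability measures have norm $1$. We view $L^1(G)$ as the ideal of absolutely continuous finite measures on $G$, and **fix a dense sequence $(f_k)_{k\ge1}$ in its unit ball**.

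Convolution is written as juxtaposition, and points are identified with Dirac masses. So if $\eta$ is a measure on $G$ and $\xi$ is a measure on a $G$-space, $\eta\xi$ is the image of $\eta\otimes\xi$ under the action map, and $\|\eta\xi\|\le\|\eta\|\|\xi\|$. The image of $\eta$ under inversion is $\check\eta$.

For a closed subgroup $H$, let $\|\eta\|_{G/H}$ be the norm of the image of $\eta$ in $G/H$. If $x$ is a point of a Polish $G$-space, the orbit map $G/G_x\to Gx$ is a Borel isomorphism. Hence
$$\|\eta\|_{G/G_x}=\|\eta x\|. \tag{2.1}$$

On a Polish space we fix a complete compatible metric $d\le1$. The metric
$$D(\xi,\xi')=\sup\Big\{\int\varphi\,d(\xi-\xi'):\varphi\text{ is 1-Lipschitz}\Big\}$$
on probability measures is complete and induces weak convergence.

Let $\mu$ be admissible. Let $\omega=(g_1,g_2,\dots)$ be independent with law $\mu$, let $T$ be the shift, and put $w_n=g_1\cdots g_n$. A bounded Borel function $h$ is *harmonic* if $h(g)=\int h(gk)\,d\mu(k)$ for all $g$. Such functions are continuous. A probability measure $\nu$ on a Polish $G$-space $X$ is *stationary* if $\mu\nu=\nu$. Stationary measures are quasi-invariant, and they exist when $X$ is compact.

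We use the following known facts. For (F1) and (F2) see [F2, BS].

- **(F1)** If $\nu$ is stationary, the weak limit $\nu_\omega=\lim w_n\nu$ exists almost surely, and $\mathbb E\,\nu_\omega=\nu$ and $\nu_\omega=g_1\nu_{T\omega}$. One calls $(X,\nu)$ a *$\mu$-boundary* if $\nu_\omega$ is almost surely a Dirac mass $\delta_{y(\omega)}$. In that case, for $\varphi\in L^\infty(\nu)$, the harmonic function $\mathcal P\varphi(g)=\int\varphi\,d(g\nu)$ satisfies $\mathcal P\varphi(w_n)\to\varphi(y(\omega))$ almost surely.
- **(F2)** The $\mu$-boundaries are exactly the equivariant measurable factors of the Poisson boundary. A $\mu$-boundary is the Poisson boundary if and only if every bounded harmonic function has the form $\mathcal P\varphi$.
- **(F3)** Almost every point of the Poisson boundary has an amenable stabilizer [Z, AEG].
- **(F4)** Every non-empty compact convex $G$-space receives a continuous equivariant map from $\partial_FG$. If $X$ is a $G$-boundary with factor map $\pi:\partial_FG\to X$, then $z\mapsto\delta_{\pi(z)}$ is the only continuous equivariant map $\partial_FG\to\operatorname{Prob}(X)$ [F2, G].
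- **(F5)** The stabilizer map $\partial_FG\to\operatorname{Sub}(G)$ is continuous (Le Boudec–Tsankov [LT]; for discrete groups this follows from a theorem of Frolík).

## 3. A criterion for being the Poisson boundary

For $0<t<1$ and a probability measure $\kappa$ on $G$, define the probability measure
$$R(t,\kappa)=t\sum_{j\ge0}(1-t)^j\kappa^j .$$
For a walk with step law $(1-t)\kappa+t\lambda$, this is the law of the position just before the first $\lambda$-step.

**Lemma 3.1.** *Let $\kappa,\lambda$ be probability measures on $G$, let $\alpha=R(t,\kappa)$, and suppose that $\|\mu-(1-t)\kappa-t\lambda\|\le\varepsilon t$. Then:*

1. *$\|\nu-\alpha\lambda\nu\|\le\varepsilon$ for every $\mu$-stationary probability measure $\nu$ on a Polish $G$-space.*
2. *$|\int h\,df|\le\|f\alpha\lambda\|+\varepsilon$ for every $\mu$-harmonic $h$ with $|h|\le1$ and every $f\in L^1(G)$ with $\|f\|\le1$.*

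*Proof.* Put $\mu'=(1-t)\kappa+t\lambda$. Since $\alpha(\delta_e-(1-t)\kappa)=t\delta_e$, we have
$$\delta_e-\alpha\lambda=t^{-1}\alpha(\delta_e-\mu')=t^{-1}\alpha(\delta_e-\mu)+t^{-1}\alpha(\mu-\mu').$$
The last term has norm at most $\varepsilon$. For (1), multiply on the right by $\nu$ and use $(\delta_e-\mu)\nu=0$. For (2), multiply on the left by $f$ and use that $h$ has integral zero against every measure of the form $\eta(\delta_e-\mu)$. ∎

Let $x$ be a point of a Polish $G$-space $X$, let $\alpha$ be a probability measure on $G$, and let $n\ge1$. Call a Borel neighbourhood $U$ of $x$ *$(\alpha,n)$-small* if:

- **(S1)** $\int d(gy,gx)\,d\alpha(g)\le 1/n$ for all $y\in U$;
- **(S2)** $\|f_k\alpha x\|\le\|f_k\alpha\xi\|+1/n+2\xi(X\setminus U)$ for all $k\le n$ and all $\xi\in\operatorname{Prob}(X)$.

Condition (S1) implies
$$D(\alpha\xi,\alpha x)\le 1/n+\xi(X\setminus U)\qquad(\xi\in\operatorname{Prob}(X)). \tag{3.1}$$

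**Lemma 3.2.** *Every Borel neighbourhood of $x$ of sufficiently small diameter is $(\alpha,n)$-small.*

*Proof.* The integral in (S1) is continuous in $y$ and vanishes at $x$.

For $k\le n$, choose a continuous $\varphi_k:X\to[-1,1]$ such that the function
$$\Phi_k(y)=\int\varphi_k(gy)\,d(f_k\alpha)(g)$$
satisfies $\Phi_k(x)>\|f_k\alpha x\|-1/n$. Since $\Phi_k$ is continuous, the same lower bound holds on $U$ if $U$ is small enough. As $|\Phi_k|\le1$,
$$\|f_k\alpha\xi\|\ge\int\Phi_k\,d\xi\ge\|f_k\alpha x\|-1/n-2\xi(X\setminus U).\qquad∎$$

**Proposition 3.3.** *Let $\mu$ be admissible, let $\nu$ be a stationary probability measure on a Polish $G$-space $X$, and let $x\in X$. For each $n\ge1$, suppose we are given $t_n\in(0,1)$, probability measures $\kappa_n,\lambda_n$ on $G$, and an $(\alpha_n,n)$-small neighbourhood $U_n$ of $x$, where $\alpha_n=R(t_n,\kappa_n)$. Suppose that for some $\varepsilon_n\to0$:*

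- **(C1)** $\|\mu-(1-t_n)\kappa_n-t_n\lambda_n\|\le\varepsilon_nt_n$;
- **(C2)** $(\lambda_n\nu)(X\setminus U_n)\le\varepsilon_n$.

*Then $\alpha_nx\to\nu$ weakly and $(X,\nu)$ is a $\mu$-boundary. If moreover*

- **(C3)** $\|f_k\alpha_n\lambda_n\|\le\|f_k\alpha_nx\|+\varepsilon_n$ *for all* $k\le n$,

*then $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.*

*Proof.* Lemma 3.1 gives $\|\nu-\alpha_n\lambda_n\nu\|\le\varepsilon_n$. By (3.1) and (C2), $D(\alpha_n\lambda_n\nu,\alpha_nx)\le1/n+\varepsilon_n$. So $\alpha_nx\to\nu$.

By (F1), the measure $m=\mathbb E(\nu_\omega\otimes\nu_\omega)$ on $X\times X$ is stationary and has both marginals equal to $\nu$. By (C2), $\lambda_nm$ gives $U_n\times U_n$ mass at least $1-2\varepsilon_n$. Lemma 3.1 applied to $m$, followed by (S1), gives
$$\int d(y,y')\,dm\le\varepsilon_n+\int d(y,y')\,d(\alpha_n\lambda_nm)\le3\varepsilon_n+2/n .$$
Hence $m$ is carried by the diagonal. This forces $\nu_\omega$ to be a Dirac mass almost surely.

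Now assume (C3), and let $h$ be harmonic with $|h|\le1$. For $n\ge k$, apply in turn Lemma 3.1(2), then (C3), then (S2) with (C2), and finally Lemma 3.1(1):
$$\begin{aligned}
\Big|\int h\,df_k\Big|&\le\|f_k\alpha_n\lambda_n\|+\varepsilon_n\\
&\le\|f_k\alpha_nx\|+2\varepsilon_n\\
&\le\|f_k\alpha_n\lambda_n\nu\|+1/n+4\varepsilon_n\\
&\le\|f_k\nu\|+1/n+5\varepsilon_n .
\end{aligned}$$
Let $n\to\infty$. By density and homogeneity,
$$\Big|\int h\,df\Big|\le\|f\nu\|\qquad\text{for all } f\in L^1(G).$$

Since $\nu$ is quasi-invariant, the measures $f\nu$ form a linear subspace of $L^1(X,\nu)$. The inequality says that $f\nu\mapsto\int h\,df$ is a well-defined bounded functional on this subspace. By Hahn–Banach there is $\varphi\in L^\infty(\nu)$ with
$$\int h\,df=\int\varphi\,d(f\nu)=\int\mathcal P\varphi\,df\qquad\text{for all } f\in L^1(G).$$
Both $h$ and $\mathcal P\varphi$ are continuous, so $h=\mathcal P\varphi$. Now (F2) applies. ∎

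## 4. Averaging lemmas

Let $\mathcal U$ be the algebra of bounded functions $F$ on $G$ for which $g\mapsto F(g\,\cdot)$ is continuous in the supremum norm. Let $K$ be the set of means on $\mathcal U$, with the weak\* topology and the action $(gm)(F)=m(F(g\,\cdot))$. It is a compact convex $G$-space, and the finitely supported probability measures on $G$ are dense in it.

**Lemma 4.1.** *Let $H$ be a closed subgroup of $G$. Let $C$ be a convex set of finitely supported probability measures on $G$ whose closure in $K$ contains an $H$-invariant mean $m$. Then for all $\eta_1,\dots,\eta_n\in L^1(G)$ and $\varepsilon>0$ there is $\rho\in C$ with*
$$\|\eta_k\rho\|\le\|\eta_k\|_{G/H}+\varepsilon\qquad(k\le n).$$
*If $H$ is amenable, this applies to the set $C$ of all finitely supported probability measures on $H$.*

*Proof.* Put $c=\inf_{\rho\in C}\sum_k\|\eta_k\rho\|$. Hahn–Banach, applied in $L^1(G)^n$ with the sum norm, gives $\varphi_k\in L^\infty(G)$ of norm at most $1$ with
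$$\sum_k\int\varphi_k\,d(\eta_k\rho)\ge c\qquad(\rho\in C).$$
For $\eta\in L^1(G)$, the function $g\mapsto\int\varphi_k\,d(\eta g)$ lies in $\mathcal U$, because $g\mapsto\eta g$ is norm continuous. Let $\ell_k(\eta)$ be the value of $m$ on this function. Then $\ell_k$ is a functional of norm at most $1$, and $\ell_k(\eta s)=\ell_k(\eta)$ for $s\in H$. Letting $\rho\to m$ gives $\sum_k\ell_k(\eta_k)\ge c$.

For $u\in\mathcal M$, the function $g\mapsto\ell_k(ug)$ is continuous, right $H$-invariant and bounded by $1$. Therefore
$$\ell_k(u\eta_k)=\int\ell_k(ug)\,d\eta_k(g)\le\|\eta_k\|_{G/H}.$$
Letting $u$ run through an approximate identity, we get $c\le\sum_k\|\eta_k\|_{G/H}$.

To bound each term separately, note that the same argument applies to $a_1\eta_1,\dots,a_n\eta_n$ for any $a_k\ge0$. Thus
$$\inf_{\rho\in C}\sum_ka_k\big(\|\eta_k\rho\|-\|\eta_k\|_{G/H}\big)\le0. \tag{4.1}$$
Let $S$ be the set of $v\in\mathbb R^n$ for which some $\rho\in C$ satisfies $v_k\ge\|\eta_k\rho\|-\|\eta_k\|_{G/H}$ for all $k$. This set is convex. If it missed $(-\infty,\varepsilon)^n$, separation would give a probability vector $(a_k)$ with $\sum a_kv_k\ge\varepsilon$ on $S$. This contradicts (4.1), so the required $\rho$ exists.

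Finally, the closure in $K$ of the finitely supported probability measures on $H$ is a compact convex $H$-space. If $H$ is amenable, it contains a fixed point. ∎

Call a point $x$ of a Polish $G$-space a *Reiter point* if the following holds. For all $\eta_1,\dots,\eta_n\in L^1(G)$, all $\varepsilon>0$ and every open $U\ni x$, there is a finitely supported probability measure $\rho$ on $G$ with
$$(\operatorname{supp}\rho)\,x\subset U,\qquad\|\eta_k\rho\|\le\|\eta_kx\|+\varepsilon\quad(k\le n).$$

**Lemma 4.2.** *Let $X$ be a metrizable $G$-boundary with factor map $\pi:\partial_FG\to X$. A point $x\in X$ is a Reiter point in each of the following cases:*

1. *$G_x$ is amenable;*
2. *$G_x=G_z$ for some $z\in\pi^{-1}(x)$.*

*Proof.* Case (1) follows from Lemma 4.1 and (2.1).

For (2), use (F4) to choose a continuous equivariant map $z'\mapsto m_{z'}$ from $\partial_FG$ to $K$. The mean $m_z$ is invariant under $G_z=G_x$.

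For $\psi\in C(X)$, the function $g\mapsto\psi(gx)$ lies in $\mathcal U$. Hence $\rho\mapsto\rho x$ extends to a continuous equivariant map $K\to\operatorname{Prob}(X)$. By the uniqueness in (F4), this map sends $m_z$ to $\delta_{\pi(z)}=\delta_x$.

Take a net of finitely supported probability measures $\rho_i\to m_z$. Then $\rho_ix\to\delta_x$, so $\rho_i\{g:gx\in U\}\to1$. Conditioning $\rho_i$ on this set does not change the limit. So $m_z$ lies in the closure of the convex set of finitely supported probability measures $\rho$ with $(\operatorname{supp}\rho)x\subset U$. Apply Lemma 4.1 and (2.1). ∎

Case (2) is needed because, for non-discrete $G$, the stabilizers in $\partial_FG$ are a priori only relatively amenable in the sense of [CM].

**Lemma 4.3.** *Let $X$ be a $G$-boundary, let $V\subset X$ be open and non-empty, and let $\varepsilon>0$. There is a finitely supported probability measure $\sigma$ on $G$ with $(\sigma\xi)(V)\ge1-\varepsilon$ for all $\xi\in\operatorname{Prob}(X)$.*

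*Proof.* Choose $\psi\in C(X)$ with $0\le\psi\le1_V$ and $\max\psi=1$. It suffices to show that the convex hull of the functions $y\mapsto\psi(gy)$, $g\in G$, meets the open convex set $\{\varphi\in C(X):\min\varphi>1-\varepsilon\}$.

If it does not, Hahn–Banach gives a probability measure $\xi$ with $\int\psi\,d(g\xi)\le1-\varepsilon$ for all $g$. This is impossible, since $\overline{G\xi}$ contains every Dirac mass. ∎

## 5. Proofs of Theorems A and B

**Proposition 5.1.** *A metrizable $G$-boundary $X$ with a Reiter point $x$ satisfies (c) and (d) of Theorem A.*

*Proof.* Let $\mathcal N$ be $\mathcal M$ or $\mathcal M_s$. All balls below are open balls of $\mathcal N$.

First, a typical $\mu\in\mathcal N$ has full support, and so is admissible. Indeed, for a non-empty open $W\subset G$, choose $\lambda\in\mathcal M_s$ with $\lambda(W)\ge1/2$. For $\kappa\in\mathcal N$ and $0<t<1$, the ball of radius $t/2$ about $(1-t)\kappa+t\lambda$ lies in $B(\kappa,3t)$ and misses $\{\mu:\mu(W)=0\}$. So this set is porous. Now let $W$ range over a countable base.

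Fix $n\ge1$, $\kappa\in\mathcal N$ and $0<t<1$, and put $\alpha=R(t,\kappa)$. Make the following choices in order.

1. By Lemma 3.2, choose an open $(\alpha,n)$-small neighbourhood $U$ of $x$.
2. Since $x$ is a Reiter point, choose a finitely supported $\rho$ with $(\operatorname{supp}\rho)x\subset U$ and $\|f_k\alpha\rho\|\le\|f_k\alpha x\|+1/n$ for $k\le n$.
3. The set $V=\bigcap_{g\in\operatorname{supp}\rho}g^{-1}U$ is an open neighbourhood of $x$. Choose $\sigma$ for $V$ and $\varepsilon=1/n$ by Lemma 4.3.
4. Take any $u\in\mathcal M$ and put $\lambda=\rho\,\sigma\,u\,\check u\,\check\sigma\,\check\rho\in\mathcal M_s$.

Then, for all $\xi\in\operatorname{Prob}(X)$ and $k\le n$,
$$(\lambda\xi)(X\setminus U)\le1/n,\qquad\|f_k\alpha\lambda\|\le\|f_k\alpha\rho\|\le\|f_k\alpha x\|+1/n. \tag{5.1}$$

Let $B_{n,\kappa,t}$ be the ball of radius $t/n$ about $(1-t)\kappa+t\lambda$, and put $O_n=\bigcup_{\kappa,t}B_{n,\kappa,t}$. Since $B_{n,\kappa,t}\subset B(\kappa,3t)$, the complement of $O_n$ is porous. So a typical $\mu$ is fully supported and lies in every $O_n$.

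Fix such a $\mu$. For each $n$, choose a ball $B_{n,\kappa_n,t_n}$ containing it, with associated data $\alpha_n,U_n,\lambda_n$. By (5.1), conditions (C1)–(C3) hold with $\varepsilon_n=1/n$ for *every* $\mu$-stationary $\nu$ on $X$. By Proposition 3.3, $(X,\nu)$ is the Poisson boundary and $\nu=\lim\alpha_nx$. The latter identity proves that $\nu$ is unique. ∎

**Proof of Theorem A.** Lemma 4.2(1) and Proposition 5.1 show that (a) implies (c) and (d). Each of (c) and (d) implies (b) by the Baire category theorem. Finally, (b) implies (a) by (F3). ∎

**Proof of Theorem B.** The set $\{(g,L):g\notin L\}$ is open in the $\sigma$-compact metrizable space $G\times\operatorname{Sub}(G)$, so it is $\sigma$-compact. By (F5), the map $(g,z)\mapsto(g,G_z)$ on $G\times\partial_FG$ is continuous and proper. Hence
$$\Omega=\{(g,z)\in G\times\partial_FG: gz\ne z\}$$
is $\sigma$-compact.

The open sets $\{(g,z):\varphi(gz)\ne\varphi(z)\}$, for $\varphi\in C(\partial_FG)$, cover $\Omega$, so countably many of them do. The corresponding functions and their translates generate a closed unital invariant subalgebra of $C(\partial_FG)$. This subalgebra is separable, because $G$ is separable and acts norm-continuously.

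Its spectrum is a metrizable factor $\pi:\partial_FG\to X$, hence a $G$-boundary. By construction, $G_{\pi(z)}=G_z$ for all $z$. So $x\mapsto G_x$ is a continuous map of $X$ onto $\mathcal A_G$. By Lemma 4.2(2) and Proposition 5.1, $X$ satisfies (c) and (d), and therefore also (a) and (b).

Let $\mu$ be as in (c) or (d), with stationary measure $\nu$ on $X$. Let $\theta$ be any $\mu$-stationary probability measure on $\mathcal A_G$. Its lifts to $X$ form a non-empty compact convex set preserved by the continuous affine map $\xi\mapsto\mu\xi$. So some lift is stationary, and that lift must be $\nu$. Thus $\theta$ is the image of $\nu$ under the stabilizer map. ∎

## 6. Proof of Theorem C

### Part (1)

Let $V\subset X$ be open with $\nu(V)>0$. By (F1), $M_n=(w_n\nu)(V)$ converges almost surely to $1_V(y(\omega))$. So there are $b_j\in G$ with $(b_j\nu)(V)\to1$.

If $\mu$ is symmetric, we can also arrange that $(b_j^{-1}\nu)(V)\to1$. To see this, put $M_n'=(g_{2n}^{-1}\cdots g_{n+1}^{-1}\nu)(V)$. Then $M_n'$ is independent of $M_n$, and the pair $\big(M_n',(w_{2n}^{-1}\nu)(V)\big)$ has the same law as $(M_n,M_{2n})$. Since $M_{2n}-M_n\to0$ in probability, for each $\varepsilon>0$ we get
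$$\liminf_n\ \mathbb P\big[(w_{2n}\nu)(V)>1-\varepsilon\ \text{ and }\ (w_{2n}^{-1}\nu)(V)>1-\varepsilon\big]\ge\nu(V)^2>0 .$$
This provides the required sequence.

Fix $u\in\mathcal M$ equivalent to Haar measure. Since $u\nu\ll\nu$, we have
$$\int u\{g:b_jgx\notin V\}\,d\nu(x)=(b_ju\nu)(X\setminus V)\to0 .$$
Along a subsequence, therefore, $u\{g:b_jgx\notin V\}\to0$ for $\nu$-almost every $x$. In the symmetric case, we pass to a further subsequence so that the same holds for $b_j^{-1}$.

Do this for every $V$ of positive measure in a countable base. Let $x\in\operatorname{supp}\nu$ belong to all the resulting conull sets. The orbit of $x$ meets each such $V$, so it is dense in the invariant set $\operatorname{supp}\nu$.

Choose basic neighbourhoods $V_n$ shrinking to $x$. Choose $b_n$ with $u\{g:b_ngx\notin V_n\}<2^{-n}$, and in the symmetric case with the same bound for $b_n^{-1}$. By Borel–Cantelli, $x$ is focal, and it is bifocal in the symmetric case. ∎

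### Part (2)

We prove a more general statement, which is also needed for Theorem D.

**Proposition 6.1.** *Let $x$ be a focal point of a Polish $G$-space $X$, and let $H\le G_x$ be closed and amenable. There are a fully supported $\mu\in\mathcal M$, a $\mu$-stationary $\nu$ with support $\overline{Gx}$, and data as in Proposition 3.3 satisfying (C1), (C2) and*

- **(C3′)** $\|f_k\alpha_n\lambda_n\|\le\|f_k\alpha_n\|_{G/H}+\varepsilon_n$ *for all* $k\le n$.

*If $x$ is bifocal, $\mu$ can be chosen symmetric. If $G$ is countable and $H=\{e\}$, then $\mu$ can in addition be chosen of finite entropy.*

*Proof.* **Set-up.** Put $t_n=1/(n+1)$ for $n\ge0$ and $p_n=t_{n-1}-t_n=1/(n(n+1))$ for $n\ge1$. We will choose $\tau_n\in\mathcal M$ and set
$$\mu=\sum_{n\ge1}p_n\tau_n,\qquad\mu_n=\sum_{j\le n}p_j\tau_j,\qquad\alpha_n=t_n\sum_{i\ge0}\mu_n^i=t_n(\delta_e-\mu_n)^{-1}.$$
Here $\alpha_0=\delta_e$, and $\alpha_n$ depends only on $\tau_1,\dots,\tau_n$. For $n\ge1$ put
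$$\kappa_n=\mu_n/(1-t_n),\qquad\lambda_n=t_n^{-1}\sum_{j>n}p_j\tau_j .$$
These are probability measures, $\alpha_n=R(t_n,\kappa_n)$, and $\mu=(1-t_n)\kappa_n+t_n\lambda_n$. So (C1) holds automatically.

We have $(\delta_e-\mu_{n-1})\alpha_n=t_n\delta_e+p_n\tau_n\alpha_n$. Multiply this on the left by $\alpha_{n-1}/t_{n-1}$, and use $t_n/t_{n-1}=1-t_n$ and $p_n/t_{n-1}=t_n$. This gives
$$\alpha_n=\alpha_{n-1}\theta_n,\qquad\text{where }\ \theta_n=(1-t_n)\delta_e+t_n\tau_n\alpha_n. \tag{6.1}$$
In particular $\alpha_n\ge(1-t_n)\alpha_{n-1}$.

**Induction.** Fix measures $c_n\in\mathcal M_s$ whose supports have dense union, and put $U_0=X$. Suppose that $\tau_j$ and open neighbourhoods $U_j$ of $x$ have been chosen for $j<n$.

By Lemma 4.1, choose a finitely supported probability measure $\rho_n$ on $H$ with
$$\|f_k\alpha_i\rho_n\|\le\|f_k\alpha_i\|_{G/H}+t_n\qquad(k\le i<n). \tag{6.2}$$
Since $H$ fixes $x$, there are open neighbourhoods $O$ of $e$ and $W$ of $x$ with $(\operatorname{supp}\rho_n)\,O\,W\subset U_{n-1}$. Choose $u_n\in\mathcal M_s$ carried by $O$.

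The measure $u_n\check\rho_n\alpha_{n-1}$ is absolutely continuous. So focality gives $b\in G$ with
$$(b\,u_n\check\rho_n\alpha_{n-1}x)(W)\ge1-t_n .$$
Put $\zeta_n=\delta_b$. In the bifocal case, require the same inequality for $b^{-1}$, and put $\zeta_n=(\delta_b+\delta_{b^{-1}})/2$ instead. Define
$$\tau_n=(1-t_n)\,\rho_nu_n\zeta_nu_n\check\rho_n+t_nc_n .$$
This measure is symmetric in the bifocal case.

By construction, $(\tau_n\alpha_{n-1}x)(U_{n-1})\ge(1-t_n)^2$. By (6.1),
$$(\tau_n\alpha_nx)(U_{n-1})\ge(1-t_n)^3>1-3t_n .$$
Hence the following two inequalities hold at $y=x$:
$$(\tau_n\alpha_ny)(X\setminus U_{n-1})<3t_n,\qquad(\theta_ny)(X\setminus U_{n-1})<3t_n^2. \tag{6.3}$$
Their left sides are upper semicontinuous in $y$, because $X\setminus U_{n-1}$ is closed. Choose an open neighbourhood $U_n\subset U_{n-1}$ of $x$, of diameter at most $1/n$, such that (6.3) holds for all $y\in U_n$ and $\overline{U_n}$ is $(\alpha_n,n)$-small. This completes the induction.

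The resulting $\mu$ is fully supported, and it is symmetric in the bifocal case.

**The stationary measure.** For $N\ge n$, put $\xi_{n,N}=\theta_{n+1}\cdots\theta_Nx$, with $\xi_{N,N}=\delta_x$. By (6.1), $\alpha_Nx=\alpha_n\xi_{n,N}$. The second inequality in (6.3) gives
$$\xi_{j-1,N}(X\setminus U_{j-1})\le3t_j^2+\xi_{j,N}(X\setminus U_j).$$
Summing over $n<j\le N$,
$$\xi_{n,N}(X\setminus U_n)\le3\sum_{j>n}t_j^2\le3t_n. \tag{6.4}$$
By (3.1), $D(\alpha_Nx,\alpha_nx)\le1/n+3t_n$. So $\alpha_Nx$ converges weakly to a probability measure $\nu$ carried by $\overline{Gx}$.

Since $\alpha_N=t_N\delta_e+\mu_N\alpha_N$, we have $\|\mu\alpha_N-\alpha_N\|\le2t_N$. Convolution by $\mu$ is weakly continuous, so $\mu\nu=\nu$.

**Condition (C2) and the support.** The first inequality in (6.3), together with (6.4), gives $(\tau_j\alpha_Nx)(U_{j-1})\ge1-6t_j$ for $N\ge j$. Letting $N\to\infty$, we get $(\tau_j\nu)(\overline{U_{j-1}})\ge1-6t_j$. The sets $U_j$ decrease, so averaging over $j>n$ gives
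$$(\lambda_n\nu)(\overline{U_n})\ge1-6t_n .$$
This is (C2) for the neighbourhoods $\overline{U_n}$, with $\varepsilon_n=6t_n$.

The support of $\nu$ is $G$-invariant, so it carries $\lambda_n\nu$. It therefore meets $\overline{U_n}$ for all large $n$, and so contains $x$. Thus $\operatorname{supp}\nu=\overline{Gx}$.

**Condition (C3′).** For $k\le n<j$, the definition of $\tau_j$ and (6.2) give
$$\|f_k\alpha_n\tau_j\|\le\|f_k\alpha_n\rho_j\|+t_j\le\|f_k\alpha_n\|_{G/H}+2t_j .$$
Averaging over $j>n$ gives (C3′).

**Entropy.** Suppose that $G=\{a_1,a_2,\dots\}$ and $H=\{e\}$. Take $u_n=\rho_n=\delta_e$ and $c_n=(\delta_{a_n}+\delta_{a_n^{-1}})/2$. Each $\tau_n$ then has at most four atoms. So the entropy of $\mu$ is at most $\log4-\sum p_n\log p_n<\infty$. ∎

For Theorem C(2), take $H=G_x$. By (2.1), condition (C3′) is then (C3), and Proposition 3.3 applies. The final assertion of Theorem C follows from parts (1) and (2) and from (F3). ∎

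**Proof of Corollary E.** A topologically free metrizable boundary $X$ has a point with trivial stabilizer, by the Baire category theorem. Any lift of this point to $\partial_FG$ also has trivial stabilizer, so $\mathcal A_G=\{\{e\}\}$.

By Theorems A and B, there is an admissible symmetric measure for which $(X,\nu)$ is the Poisson boundary and the action is essentially free. By Theorem C(1), $X$ has a bifocal point with trivial stabilizer. Apply Theorem C(2). ∎

## 7. Proof of Theorem D

Here $G$ is countable.

**A non-free boundary gives a focal subgroup.** Suppose that $\mu$ is non-degenerate and that the action on its Poisson boundary $(B,\beta)$ is not essentially free. By (F2), the image of $\beta$ under the stabilizer map makes $\operatorname{Sub}(G)$ a $\mu$-boundary. By Theorem C(1) and (F3), almost every stabilizer is amenable and focal, and it is bifocal if $\mu$ is symmetric. With positive probability it is also non-trivial.

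**A focal subgroup gives a non-free boundary.** Let $H\ne\{e\}$ be amenable and focal. Apply Proposition 6.1 to the space $X=\operatorname{Sub}(G)$, the point $x=H$ and the subgroup $H\le G_x=N_G(H)$. We obtain a fully supported $\mu$, symmetric if $H$ is bifocal, and a stationary measure $\nu$.

By Proposition 3.3, $\alpha_nx\to\nu$ and $(X,\nu)$ is a $\mu$-boundary. Let $L:(B,\beta)\to(X,\nu)$ be the factor map from the Poisson boundary.

Fix $s\in H\setminus\{e\}$, and let $E\subset\operatorname{Sub}(G)$ be the clopen set of subgroups not containing $s$. Since $H\in\operatorname{supp}\nu$, we have $\nu(E)<1$.

Let $h$ be harmonic with $|h|\le1$. Lemma 3.1(2) and (C3′) give
$$\Big|\int h\,df\Big|\le\liminf_n\|f\alpha_n\|_{G/H}$$
for each $f=f_k$, and hence for all $f\in\ell^1(G)$.

Take $f=\delta_{sg}-\delta_g$. The cosets $sgqH$ and $gqH$ coincide exactly when $s\in(gq)H(gq)^{-1}$. Therefore $\|f\alpha_n\|_{G/H}\le2(g\alpha_nx)(E)$. Since $E$ is clopen, we can pass to the limit:
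$$|h(sg)-h(g)|\le2(g\nu)(E)\qquad(g\in G).$$

Apply this to $h=\mathcal P\varphi$, where $\varphi:B\to[-1,1]$ is measurable. The inequality becomes
$$|\mathcal P(\varphi\circ s-\varphi)|\le2\,\mathcal P(1_E\circ L).$$
Evaluate at $w_n$ and let $n\to\infty$. By (F1),
$$|\varphi(s\xi)-\varphi(\xi)|\le2\cdot1_E(L(\xi))\qquad\text{for $\beta$-almost every }\xi .$$
Let $\varphi$ range over a countable family separating the points of $B$. Then $s$ fixes almost every point of $L^{-1}(X\setminus E)$, a set of measure $1-\nu(E)>0$. So the action is not essentially free.

**The example.** Let $F_2=\langle a,a'\rangle$ and $G=F_2\wr\mathbb Z=(\bigoplus_{\mathbb Z}F_2)\rtimes\mathbb Z$. A wreath product with a non-trivial C\*-simple lamp group is C\*-simple (see [CGS, §3.1]), so $G$ is C\*-simple.

Let $G$ act on the Polish space $X=(F_2/\langle a\rangle)^{\mathbb Z}$ by
$$((\phi,k)y)_i=\phi(i)\,y_{i-k}.$$
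Let $x$ be the constant sequence $\langle a\rangle$. Its stabilizer is the amenable group $\langle a\rangle\wr\mathbb Z$.

For every $g\in G$, the sequence $gx$ differs from $x$ in finitely many coordinates. So if $b$ generates the shift, then $b^{\pm n}gx\to x$. Thus $x$ is bifocal. By Theorem C(2), $X$ is the Poisson boundary of a fully supported symmetric measure.

For $y\in X$, write $y_i=v_i\langle a\rangle$. The intersection of $G_y$ with the $i$-th copy of $F_2$ is $v_i\langle a\rangle v_i^{-1}$. This subgroup is non-trivial, and it determines $y_i$ because $\langle a\rangle$ is its own normalizer in $F_2$. So all stabilizers are non-trivial and $y\mapsto G_y$ is injective. ∎
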